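\documentclass[envcountsame,11pt]{llncs}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\Block}{Block}
\DeclareMathOperator{\Fold}{Fold}

\title{\LARGE The Complexity of the Abstract Simplex Method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
An abstract linear program retains one property of a linear program: in every
face, a local optimum is a global optimum. Equivalently, it is a shelling of a
pure simplicial complex. We study how many pivots the simplex method needs in
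this model under the best possible pivot rule. The Kalai--Kleitman upper bound
uses much less than shellability, since it holds for all connected layer
families. Our first theorem shows that shellability cannot do much better. Any
layer family of length $K$ on $g$ points yields, for every $j$, an abstract
linear program with at most $3K(3g^2)^j$ constraints on which every pivot rule
needs $K^j$ pivots. Our second theorem is the explicit lower bound
$n^{\Omega(\sqrt{\log\log n})}$ for every pivot rule, where $n$ is the number of
constraints. The same bound holds for the diameter of shellable complexes, and
hence of Cohen--Macaulay complexes. The proofs are elementary, and are
independent of a recently reported counterexample to the polynomial Hirsch
conjecture.
\end{abstract}

\section{Introduction}

Most negative results about the simplex method concern a single pivot rule. Klee
and Minty showed that Dantzig's rule can take exponential time~\cite{KM72}, and
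Fearnley and Savani showed that predicting its behaviour is
PSPACE-complete~\cite{FS15}. Such proofs steer the rule along a long path, and
they leave open whether a better rule would find a short one. To defeat all
rules at once, one needs an instance in which no short path exists.

We study this question in the combinatorial model of the simplex method. Record
each vertex of a simple polyhedron by its set of tight constraints, and list the
vertices from best to worst. This list has the property that, within any face,
every vertex other than the best has an improving pivot. An \emph{abstract
linear program} is any list of sets of equal size with this property. In the
language of combinatorial topology, it is a \emph{shelling} of a pure simplicial
complex. Its \emph{depth} is the largest number of pivots that separates a
vertex from the optimum, where pivots are not required to improve. We write
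$S(n)$ for the largest depth of an abstract linear program with at most $n$
constraints. Every pivot rule needs at least $S(n)$ pivots in the worst case,
even if it is randomized, knows the whole instance, and has unlimited time.

Kalai and Kleitman's argument~\cite{KK92} gives $S(n) \le n^{O(\log n)}$.
Eisenbrand, H\"ahnle, Razborov, and Rothvo\ss\ observed how little this argument
uses~\cite{EHRR10}. If the vertices are sorted into layers by their distance
from the optimum, then each face meets an interval of layers. We call any set
system of this kind a \emph{layering}, and we write $L(n)$ for the largest length
of a layering on $n$ points. Then $S(n) < L(n)$, and the upper bound holds for
$L(n)$.

A layering expresses only that faces are connected. Shellability is far more
restrictive: it forces every link in the complex to have no reduced homology
below its top dimension. One might therefore expect $S$ to be much smaller than
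$L$. Our first theorem shows that it is not.

\begin{theorem}
\label{thm:transfer}
Suppose that there is a layering of length $K$ on $g$ points. Then, for every
$j \ge 0$, there is an abstract linear program with at most $3K(3g^2)^j$
constraints and depth at least $K^j$.
\end{theorem}

So a single layering of length $g^\alpha$ gives an infinite family of abstract
linear programs whose depth has exponent about $\alpha/2$. In particular, the
question of whether a quasi-polynomial bound is necessary has the same answer in
the two models.

\begin{corollary}
\label{cor:equiv}
There is a $c>0$ such that $S(n) \ge n^{(\log n)^c}$ for infinitely many $n$ if
and only if there is a $c>0$ such that $L(n) \ge n^{(\log n)^c}$ for infinitely
many $n$.
\end{corollary}

We then construct long layerings, which gives our second theorem. All logarithms
are to base~$2$.

\begin{theorem}
\label{thm:lower}
For all sufficiently large $n$ we have $S(n) \ge n^{\sqrt{\log\log n}/180}$.
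\end{theorem}

Shellable complexes are Cohen--Macaulay, so Theorem~\ref{thm:lower} is also a
lower bound on the diameter of the dual graph of a Cohen--Macaulay complex.

\paragraph{\bf Scope.}
We do not realize our complexes by polytopes, so we obtain no lower bound for
linear programs given by inequalities. Chen and Wiebe~\cite{CW26} write that
OpenAI has reported polytopes whose diameter exceeds every fixed power of the
number of facets. We know that work only through their account, which states no
rate of growth. The reported statement implies that $S$ and $L$ are
superpolynomial, and we claim no priority for this qualitative fact. It does not
give the reduction in Theorem~\ref{thm:transfer}, the equivalence in
Corollary~\ref{cor:equiv}, or the rate in Theorem~\ref{thm:lower}. None of our
proofs depends on it.

\paragraph{\bf Techniques.}
It is easy to multiply the depth of a program by $K$: we chain together $K$
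disjoint copies. This also multiplies the number of constraints by $K$. To prove
Theorem~\ref{thm:transfer}, we fold the chain so that its copies share their
constraints. The main gadget is a \emph{register}, which can display any one of a
set of mutually exclusive constraints. A layering of length $K$ allows a register
to be reused $K$ times, while storing only $g^2$ versions of each constraint. To
make the result shellable, we pad the register with \emph{blanks} that are used
for one copy only. The number of blanks depends on the number of registers, but
not on the number of constraints that they hold. So the factor $K$ enters the
size additively, and we can iterate.

For Theorem~\ref{thm:lower}, we first ignore the number of points, and ask
instead that different layers differ in a fraction $s$ of the points. We give a
recursion that achieves length $(1/s)^{\Omega(\log(1/s))}$, on an enormous ground
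set. We then take a high power of this layering, using a product in which each
factor is represented by small random samples. The size of the enormous ground
set is paid only once, rather than once for each factor.

Several ingredients have precedents. Letting one budget rise while another falls
is the device behind the lower bound in~\cite{EHRR10}. Our use of four regions in
a directed cycle follows the incidence patterns without $2$-cycles in the
counterexamples to the Hirsch conjecture~\cite{San12,MSW15}. Padding a complex
with blanks is the construction of a Bier ball~\cite{BPSZ05}, and substituting
registers for vertices is a variant of the composition of
complexes~\cite{Ayz13}. Our random samples form a disperser, and their existence
is the standard probabilistic argument.

\paragraph{\bf Related work.}
Complexity-theoretic hardness for particular pivot rules was also studied by
Disser and Skutella~\cite{DS15}, and by Adler, Papadimitriou, and
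Rubinstein~\cite{APR14}. Abstract models matter for upper bounds as well, since
the subexponential algorithms of Kalai~\cite{Kal92} and of Matou\v{s}ek, Sharir,
and Welzl~\cite{MSW96} use only combinatorial axioms. A superpolynomial query
lower bound was recently shown for acyclic unique sink orientations of
cubes~\cite{AUSO26}. In that setting short paths exist but are hard to find,
whereas in ours they do not exist.

Eisenbrand et al.\ constructed layerings of length
$\Omega(n^2/\log n)$~\cite{EHRR10}. The Polymath~3 project sought a polynomial
upper bound, and H\"ahnle conjectured a quadratic one; see Santos's
survey~\cite{San13}. The Hirsch bound holds for vertex-decomposable
complexes~\cite{PB80}, which are a subclass of the shellable ones, and for flag
normal complexes~\cite{AB14}. Recent refinements of the Kalai--Kleitman bound
appear in~\cite{BM26,LGY26}.

\paragraph{\bf Roadmap.}
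Section~\ref{sec:prelim} defines abstract linear programs.
Section~\ref{sec:layerings} introduces layerings, which are the input to our
reduction, and states the lemmas that produce long ones.
Section~\ref{sec:overview} describes the folding construction, and
Section~\ref{sec:proof} proves it correct and derives the theorems. The remaining
proofs are given in full in Appendices~\ref{app:repeat} to~\ref{app:register}.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{\bf Complexes.}
A \emph{complex} is a non-empty family of subsets of a finite set, called
\emph{faces}, that is closed under taking subsets. The elements of the ground set
are its \emph{vertices}, and the maximal faces are its \emph{facets}. From now on
we use this terminology, so a constraint is a vertex, and a basic feasible
solution is a facet. A complex is \emph{pure of rank $d$} if every facet has $d$
vertices. Two facets are \emph{adjacent} if they share $d-1$ vertices, and
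$\dist$ denotes distance in the resulting graph. For families $\cF$ and $\cF'$ on
disjoint ground sets, their \emph{join} is
$\cF * \cF' = \{\sigma \cup \sigma' : \sigma \in \cF,\ \sigma' \in \cF'\}$.

\paragraph{\bf Abstract linear programs.}
An ordering $F_1, F_2, \dots$ of the facets of a pure complex is a
\emph{shelling} if:
\begin{equation}
\label{eq:shelling}
\text{for all $i<j$ there is an $x \in F_j \setminus F_i$ such that
$F_j \setminus \{x\} \subseteq F_l$ for some $l<j$.}
\end{equation}
In words, if $F_i$ is better than $F_j$, then $F_j$ has an improving pivot that
keeps all of their common constraints tight. An \emph{abstract linear program},
or \emph{program}, is a pure complex together with a shelling. Its \emph{depth}
is $\max_j \dist(F_1,F_j)$.

The \emph{restriction} $R(F_j)$ is the set of all $x \in F_j$ such that
$F_j \setminus \{x\}$ lies in an earlier facet. By~\eqref{eq:shelling}, a subset
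of $F_j$ lies in no earlier facet if and only if it contains $R(F_j)$.

A program is \emph{$m$-coloured} if its vertices are partitioned into $m$
classes, so that no face contains two vertices from the same class. Note that the
rank is then at most $m$.

\paragraph{\bf Shellable families.}
We will assemble shellings from pieces that are not complexes. We write
$[R,F] = \{\sigma : R \subseteq \sigma \subseteq F\}$. A partition of a family
into parts $\cF_1, \cF_2, \dots$ is \emph{ordered} if, whenever
$\sigma \in \cF_i$ is a subset of $\sigma' \in \cF_j$, we have $i \le j$. A
family is \emph{$d$-shellable} if it has an ordered partition into intervals
$[R_i,F_i]$ with $|F_i| = d$.

For complexes this is the usual notion. A shelling gives the intervals
$[R(F_j),F_j]$. Conversely, suppose that a complex has such a partition, and let
$i<j$. Then $R_j \not\subseteq F_i$, and any $x \in R_j \setminus F_i$
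satisfies~\eqref{eq:shelling}.

\begin{lemma}
\label{lem:families}
We have:
\begin{enumerate}
\item The join of a $d$-shellable family and a $d'$-shellable family is
$(d+d')$-shellable.
\item A family that has an ordered partition into $d$-shellable parts is
$d$-shellable.
\end{enumerate}
\end{lemma}
\begin{proof}
A join of two intervals is an interval, so for the first claim we order the pairs
of intervals lexicographically. For the second claim we concatenate the
partitions. \qed
\end{proof}

\section{Layerings}
\label{sec:layerings}

\subsection{Slack and density}

A \emph{layering} of length $T \ge 2$ on a set $V$ is a sequence of complexes
$X_1, \dots, X_T$ on $V$, called \emph{layers}, that satisfies two conditions:
\begin{itemize}
\item \emph{Convexity.} If $r \le t \le u$, then $X_r \cap X_u \subseteq X_t$.
\item \emph{Separation.} A facet of one layer is not a face of any other layer.
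\end{itemize}
The layers need not be pure. In a program, the facets that contain a given face
form a connected graph, by~\eqref{eq:shelling}. So the complexes generated by the
facets at distance $0, 1, 2, \dots$ from $F_1$ form a layering. This shows that
$S(n) < L(n)$.

A layering has \emph{slack} $\lambda$ if $|F \setminus \sigma| \ge \lambda$
whenever $F$ is a facet of one layer and $\sigma$ is a face of another. Thus
separation is the same as having positive slack. Taking $\sigma = \emptyset$
shows that every facet has at least $\lambda$ vertices. The layering has
\emph{relative slack} $s$ if it has slack $s|V|$. It has \emph{density} $\delta$
if every face has at most $\delta|V|$ vertices.

\subsection{Long layerings}

Our first operation, which is proved correct in Appendix~\ref{app:repeat},
multiplies the length by an arbitrary factor $q$. It loses only a constant factor
in the relative slack, provided that the layering is sparse.

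\begin{lemma}
\label{lem:repeat}
Let $q \ge 2$ and $\delta = 1/(8q^2)$. Suppose that there is a layering on $g$
points with length $T$, density $\delta$, and relative slack $s$. Then there is a
layering on $4g^q$ points with length $qT$, density $\delta$, and relative slack
$s/8$.
\end{lemma}

Our second operation is a product, which is proved correct in
Appendix~\ref{app:product}. Note that the size of the product does not depend on
$|\Omega|$.

\begin{lemma}
\label{lem:product}
Let $X$ be a layering on $\Omega$ with length $T$ and slack $\kappa$, and let $Y$
be a layering on $V$ with length $T'$ and slack $\lambda$. Let $h>0$ and
$0 \le u<\lambda$. Suppose that $\type : V \times [D] \to \Omega$ has the
following property: for every $U \subseteq \Omega$ with $|U| \ge \kappa$, all but
at most $u$ points $x \in V$ have at least $h$ indices $i$ with
$\type(x,i) \in U$. Then there is a layering on $2\lceil \log T \rceil D |V|$
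points with length $TT'$ and slack $h(\lambda-u)$.
\end{lemma}

In Appendix~\ref{app:long} we combine these operations to obtain the following.

\begin{lemma}
\label{lem:long}
Let $k \ge 3$ be an integer, and let $r = 2^{3k^2}$. There is a layering of
length $2^{k^3 r}$ on at most $2^{14k^2 r}$ points.
\end{lemma}

\section{Overview}
\label{sec:overview}

Fix a layering $X_1, \dots, X_K$, and identify its ground set with $\Z_g$. Let
$P_t$ be the complex of all faces of $X_t$ that are not facets. By separation, we
have:
\begin{equation}
\label{eq:P}
X_t \cap X_u \subseteq P_t \quad\text{whenever } u \ne t.
\end{equation}
Also fix an $m$-coloured program $\Gamma$ of rank $d \ge 2$ with $n$ vertices.
Let $F_1$ be its first facet, and let $F_*$ be a facet with
$\dist(F_1,F_*) \ge D$. We will construct a program $\Fold(\Gamma)$ of depth at
least $KD$. We do this in three steps: we chain together $K$ copies of $\Gamma$,
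we build a register for each colour, and we substitute the registers into the
chain.

\subsection{The chain}

For each \emph{stage} $t \in [K]$ we take a copy of $\Gamma$, in which the vertex
$v$ is named $(t,v)$. For each $t<K$ we take $d$ new vertices
$e_{t,1}, \dots, e_{t,d}$, called \emph{spacers}. Write
$F_* = \{u_1, \dots, u_d\}$ and $F_1 = \{w_1, \dots, w_d\}$, and consider the
sequence
\begin{equation*}
(t,u_1), \dots, (t,u_d),\ e_{t,1}, \dots, e_{t,d},\ (t+1,w_1), \dots, (t+1,w_d).
\end{equation*}
A \emph{window} is a set of $d$ consecutive terms of this sequence. The first
window is $F_*$ in copy $t$, and the last is $F_1$ in copy $t+1$. The other
windows form \emph{bridge} $t$.

The \emph{chain} is the following list of facets: copy $1$ in shelling order,
then bridge $1$ from left to right, then copy $2$, and so on. The window
$E_t = \{e_{t,1}, \dots, e_{t,d}\}$ meets no copy. Every other facet of the chain
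meets exactly one copy, whose number we call the stage of the facet.

\subsection{Registers}

For each colour $c$ we build a register, and different registers have disjoint
vertex sets. The vertices of register $c$ are as follows.
\begin{itemize}
\item There is a \emph{letter} $(y,a,v)$ for every \emph{position} $y \in \Z_g$,
every \emph{label} $a \in \Z_g$, and every vertex $v$ of $\Gamma$ with colour
$c$. We call $v$ the \emph{symbol} of the letter.
\item There is a \emph{blank} $z_{y,t}$ for every position $y \in \Z_g$ and every
stage $t \in [K]$.
\end{itemize}
The letters are shared by all stages. A \emph{word} $h$ is a set of letters with
distinct positions. We write $\supp h$ for its set of positions, and $h(y)$ for
its letter at position $y$. We define three kinds of complex on the register.
\begin{itemize}
\item The \emph{idle} complex $\Lambda_t$. Its faces are the sets that have at
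most one vertex at each position, whose blanks all have stage $t$, and whose
letters form a word with support in $P_t$.
\item The \emph{transition} complex $I_t$, for $t<K$. This is defined in the same
way, except that blanks may have stage $t$ or $t+1$, and the support must lie in
$P_t \cup P_{t+1}$.
\item The \emph{active} complex $A_{t,v}$, for each vertex $v$ of colour $c$. A
pair $(h,y)$ is \emph{valid} if $h$ is a word with $y \in \supp h \in X_t$, the
symbol of $h(y)$ is $v$, and the following \emph{checksum condition} holds: if
$\supp h$ is a facet of $X_t$, then the labels of $h$ sum to $y$. The facets of
$A_{t,v}$ are the sets
\begin{equation*}
F(h,y) = h \,\cup\, \{z_{w,t} : w \notin \supp h\} \,\cup\, \{z_{y,t}\},
\end{equation*}
where $(h,y)$ is valid.
\end{itemize}

An idle register may hold letters with arbitrary symbols. Since its support is
not a facet of $X_t$, it can always accept one more letter, and so it can display
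any symbol that we like. The displayed letter is marked by the blank at the same
position. The checksum identifies this letter when the support is a facet and the
mark has been removed. The following lemma, which is proved in
Appendix~\ref{app:register}, contains everything that we need to know about
registers.

\begin{lemma}
\label{lem:register}
In every register we have:
\begin{enumerate}
\item $\Lambda_t \subseteq A_{t,v}$ and
$\Lambda_t \cup \Lambda_{t+1} \subseteq I_t$.
\item A face in $A_{t,v} \setminus \Lambda_t$ lies in no idle complex, no
transition complex, and no other active complex.
\item If a face of $I_t$ lies in $\Lambda_r$ for some $r \le t$, or in $I_r$ for
some $r<t$, then it lies in $\Lambda_t$.
\item The families $\Lambda_t$, $I_t$, and $I_t \setminus \Lambda_t$ are
$g$-shellable.
\item The families $A_{t,v}$ and $A_{t,v} \setminus \Lambda_t$ are
$(g+1)$-shellable.
\end{enumerate}
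\end{lemma}

\subsection{Blocks}

Let $F$ be a facet of the chain with stage $t$. We define $\Block(F)$ to be the
join of:
\begin{itemize}
\item the family of all sets of spacers in $F$,
\item the complex $A_{t,v}$ in the register for the colour of $v$, for every
$(t,v) \in F$, and
\item the complex $\Lambda_t$ in every other register.
\end{itemize}
We define $\Block(E_t)$ to be the join of $[\emptyset,E_t]$ with the complex
$I_t$ in every register. Each block is pure of rank $d' = gm+d$. The complex
$\Fold(\Gamma)$ is the union of all of the blocks.

The \emph{shadow} $\sh(\sigma)$ of a face $\sigma$ consists of the spacers in
$\sigma$, together with every $(t,v)$ such that the part of $\sigma$ in the
register for $v$ lies in $A_{t,v} \setminus \Lambda_t$. By part~2 of
Lemma~\ref{lem:register}, we have:
\begin{equation}
\label{eq:shadow}
\sigma \in \Block(F) \quad\text{implies}\quad \sh(\sigma) \subseteq F.
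\end{equation}

\section{The proof}
\label{sec:proof}

\subsection{The folded complex is shellable}

We order the blocks in the same way as the chain. A face of a block is \emph{new}
if it lies in no earlier block. Since blocks are complexes, their sets of new
faces form an ordered partition of $\Fold(\Gamma)$.

\begin{lemma}
\label{lem:shell}
The new faces of each block form a $d'$-shellable family. Hence $\Fold(\Gamma)$
has a shelling that starts in the first block.
\end{lemma}

\begin{proof}
First let $F$ be a facet of the chain that has a stage $t$. We define a set
$R \subseteq F$ as follows.
\begin{itemize}
\item If $F$ is the first facet of the chain, then $R = \emptyset$.
\item If $F$ lies in a copy, and is not its first facet, then $R$ is the
restriction of $F$ in that copy.
\item Otherwise $F$ lies in a bridge or is the last window of one of the
sequences, and $R$ consists of the last vertex of that window.
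\end{itemize}
We claim that $\sigma \in \Block(F)$ is new if and only if
$R \subseteq \sh(\sigma)$.

The set $R$ lies in no earlier facet of the chain. In the second case, this is
because $R$ lies in no earlier facet of copy $t$, and the preceding bridge meets
copy $t$ only inside $F_1$. In the third case, the vertex in $R$ has not appeared
before. So, by~\eqref{eq:shadow}, a face whose shadow contains $R$ is new.

Now suppose that $R \not\subseteq \sh(\sigma)$. Then $\sh(\sigma) \subseteq F'$,
where $F'$ is an earlier facet of the same copy in the second case, and the
preceding window in the third. In every register that does not contribute to the
shadow, the part of $\sigma$ lies in $\Lambda_t$. Either $F'$ has stage $t$, or
$F' = E_{t-1}$. In both cases, part~1 of Lemma~\ref{lem:register} gives
$\sigma \in \Block(F')$. This proves the claim.

So the new faces of $\Block(F)$ form the join of an interval of sets of spacers,
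a family $A_{t,v} \setminus \Lambda_t$ for each $(t,v) \in R$, a family $A_{t,v}$
for each $(t,v) \in F \setminus R$, and $\Lambda_t$ in the other registers. This
join is $d'$-shellable by Lemmas~\ref{lem:families} and~\ref{lem:register}.

It remains to consider $\sigma \in \Block(E_t)$. If $e_{t,d} \notin \sigma$, and
every register part of $\sigma$ lies in $\Lambda_t$, then $\sigma$ lies in the
block of the preceding window. Conversely, suppose that $\sigma$ lies in an
earlier block. Then $e_{t,d} \notin \sigma$, and parts~2 and~3 of
Lemma~\ref{lem:register} imply that every register part lies in $\Lambda_t$. We
classify the new faces by the last register $c$ whose part is outside
$\Lambda_t$, where $c=0$ if there is none. This is an ordered partition, and its
parts are
\begin{equation*}
[\{e_{t,d}\},E_t] * \Lambda_t^{*m}
\qquad\text{and}\qquad
[\emptyset,E_t] * I_t^{*(c-1)} * (I_t \setminus \Lambda_t) * \Lambda_t^{*(m-c)}
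\quad (1 \le c \le m).
\end{equation*}
Each part is $d'$-shellable, so Lemma~\ref{lem:families} completes the proof.
\qed
\end{proof}

\subsection{Folding creates no shortcuts}

\begin{lemma}
\label{lem:depth}
The program $\Fold(\Gamma)$ has depth at least $KD$.
\end{lemma}

\begin{proof}
We define a potential $\varphi$ on the facets of the chain. The copy of a facet
$F$ at stage $t$ has potential $(t-1)D + \min(D, \dist(F_1,F))$, and every facet
of bridge $t$ has potential $tD$.

Suppose that two facets of the chain contain a common set $\rho$ of $d-1 \ge 1$
vertices. If $\rho$ contains a spacer, then both facets lie in the same bridge,
and their potentials are equal. Otherwise $\rho$ lies in some copy $t$. If one of
the two facets lies in a bridge, then we can replace it by $F_*$ or $F_1$ in copy
$t$, which also contains $\rho$ and has the same potential. Hence, in all cases,
the potentials differ by at most~$1$.

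A register part has at most $g+1$ vertices, and it has at most $g$ unless it
contributes to the shadow. So every face satisfies
$|\sh(\sigma)| \ge |\sigma| - gm$. By~\eqref{eq:shadow}, the shadow of a facet of
$\Block(F)$ is therefore $F$. Applying the same two facts to the intersection of
two adjacent facets shows that their shadows share at least $d-1$ vertices.

Thus a pivot in $\Fold(\Gamma)$ changes the potential of the shadow by at
most~$1$. The first facet has potential $0$, and the facets in the block of $F_*$
at stage $K$ have potential $KD$. \qed
\end{proof}

\subsection{From layerings to abstract linear programs}

We can now prove Theorem~\ref{thm:transfer}. The complex $\Fold(\Gamma)$ has
$g^2n$ letters, $gKm$ blanks, and fewer than $dK$ spacers. Since $d \le m$, it
has at most $g^2 n + 2gKm$ vertices. A face contains at most one letter and at
most one blank at each position of each register, and all of its spacers come
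from one bridge. So $\Fold(\Gamma)$ can be coloured with $2gm+d \le 3gm$ colours.

Let $\Gamma_0$ be a path with two edges. This is a $2$-coloured program with rank
$2$, three vertices, and depth $1$. Let $\Gamma_{j+1} = \Fold(\Gamma_j)$. By
Lemmas~\ref{lem:shell} and~\ref{lem:depth}, $\Gamma_j$ is a program of depth at
least $K^j$. It uses at most $2(3g)^j$ colours. By induction it has at most
$3K(3g^2)^j$ vertices, because
\begin{equation*}
g^2 \cdot 3K(3g^2)^j + 2gK \cdot 2(3g)^j \le 3K(3g^2)^{j+1}.
\end{equation*}
This proves Theorem~\ref{thm:transfer}.

One direction of Corollary~\ref{cor:equiv} follows from $S(n)<L(n)$. For the
other, suppose that $L(g) \ge g^\alpha$, where $\alpha = (\log g)^c$ and $g$ is
large. We apply Theorem~\ref{thm:transfer} to the first
$K = \lceil g^\alpha \rceil$ layers, with $j = \lceil \alpha \rceil$. The program
has at most $3Kg^{6\alpha} \le n := K^8$ vertices, and its depth is at least
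$n^{\alpha/8}$. Since $\log n = \Theta((\log g)^{1+c})$, we have
$\alpha = \Omega((\log n)^{c/(1+c)})$, as required.

\subsection{The lower bound for every pivot rule}

Finally, we prove Theorem~\ref{thm:lower}. Let $k$ be the largest integer with
$30k^3 \cdot 2^{3k^2} \le \log n$. For large $n$ we have $k \ge 3$. Set
$r = 2^{3k^2}$ and $j = \lfloor \log n/(30k^2r) \rfloor$, and note that
$j \ge k$. We apply Theorem~\ref{thm:transfer} to the layering from
Lemma~\ref{lem:long}. The logarithm of the number of vertices is at most
\begin{equation*}
2 + k^3 r + j(2+28k^2r) \le 30k^2rj \le \log n.
\end{equation*}
The logarithm of the depth is at least $k^3 r j \ge (k/60)\log n$. By the choice
of $k$ we have
\begin{equation*}
\log\log n < 3(k+1)^2 + \log\bigl(30(k+1)^3\bigr) \le 9k^2.
\end{equation*}
Hence $S(n) \ge n^{k/60} \ge n^{\sqrt{\log\log n}/180}$, which proves
Theorem~\ref{thm:lower}.

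\newpage
\appendix

\section{Proof of Lemma~\ref{lem:repeat}}
\label{app:repeat}

Let $X_1, \dots, X_T$ be the given layering, and let $V$ be its ground set. We
write $X_{\le\tau}$ and $X_{\ge\tau}$ for the unions of the corresponding layers,
and $X_*$ for the union of all layers. By convexity,
$X_{\le\tau} \cap X_{\ge\tau} = X_\tau$. Note that $q\delta \le 1/8$.

The new layering has $q$ \emph{periods}, and each period runs through $X$ once.
We first describe a single \emph{region}, and then we combine four regions.

\subsection{A single region}

A region is the set $V^q$, with the uniform probability measure $\mu$. Let
$p \in [q]$. A \emph{$p$-slice} is obtained by fixing coordinates $p+1, \dots, q$
to some value $z$. A \emph{$p$-cell} $(x,z)$ is obtained by also fixing
coordinate $p$ to $x$. Thus, if $p<p'$, then every $p'$-cell is a union of
$p$-slices. For $G \subseteq V^q$ we define:
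\begin{align*}
S_p(G,z) &= \{x \in V : G \text{ meets the cell } (x,z)\},\\
H_p(G,z) &= \{x \in V : G \text{ occupies more than a $(p-1)\delta$ fraction of
the cell } (x,z)\}.
\end{align*}
We say that $G$ is \emph{$p$-tame} if $H_p(G,z) \in X_*$ for all $z$, and that
$G$ is \emph{$p$-light} if $H_p(G,z) = \emptyset$ for all $z$. We define the
following complexes.
\begin{itemize}
\item $\cA_{p,\tau}$ contains the $p$-tame sets $G$ that pass two tests. At most
a $(q-p)\delta$ fraction of the $p$-slices have $S_p(G,z) \notin X_{\le\tau}$,
and at most a $(q-p)\delta$ fraction have $S_p(G,z) \notin X_{\ge\tau}$.
\item $\cB_p$ contains the $p$-tame sets that meet at most a $(q-p)\delta$
fraction of the $p$-slices.
\item $\cL_p$ contains the $p$-light sets that meet at most a $(q-p+1)\delta$
fraction of the $p$-cells.
\item $\cC_p = \cB_p \cup \cL_p$, and
$\cU_p = \cC_p \cup \bigcup_\tau \cA_{p,\tau}$.
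\end{itemize}
We establish five properties.

\paragraph{\bf (a)}
\emph{We have $\cB_p \subseteq \cA_{p,\tau}$ for all $\tau$. For every $G$, the
set $\{\tau : G \in \cA_{p,\tau}\}$ is an interval.}

The first claim holds because every layer contains $\emptyset$. The second holds
because, as $\tau$ increases, the first test becomes easier and the second
becomes harder.

\paragraph{\bf (b)}
\emph{Every $G \in \cU_p$ occupies at most a $p\delta$ fraction of each
$p$-slice, and meets at most a $(q-p+1)\delta$ fraction of the $p$-cells.
Consequently, for $r>p$ it is $r$-light, and for $r<p$ it meets at most a
$(q-r)\delta$ fraction of the $r$-slices.}

The first bound follows from tameness, because $|H_p(G,z)| \le \delta|V|$. The
second bound is part of the definition of $\cL_p$. For $G \in \cA_{p,\tau}$, it
holds because $S_p(G,z) \in X_*$ on all but a $(q-p)\delta$ fraction of the
slices. If $r>p$, then each $r$-cell is a union of $p$-slices, and
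$p\delta \le (r-1)\delta$. If $r<p$, then each $p$-cell is a union of $r$-slices,
and $(q-p+1)\delta \le (q-r)\delta$.

\paragraph{\bf (c)}
\emph{If $p<p'$ and $G \in \cU_p \cap \cU_{p'}$, then $G \in \cB_r$ for
$p \le r<p'$, and $G \in \cC_{p'}$.}

The set $G$ is $p$-tame, and by (b) it is $r$-light for every $r>p$. The required
bounds on the slices and cells that it meets follow from (b) applied to $p'$.

\paragraph{\bf (d)}
\emph{Sets in $\cC_p$ have measure at most $q^2\delta^2 = \delta/8$. Sets in
$\cA_{p,\tau}$ have measure at most $\delta + \delta/8$.}

A set in $\cC_p$ meets at most a $q\delta$ fraction of the slices or of the
cells, and occupies at most a $q\delta$ fraction of each. For a set in
$\cA_{p,\tau}$, the cells recorded in $H_p$ have total measure at most $\delta$,
and the previous estimate applies to the other cells.

\paragraph{\bf (e)}
\emph{Let $G$ be a facet of $\cA_{p,\tau}$. Suppose that $G'$ lies in
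$\cA_{p,\tau'}$ with $\tau' \ne \tau$, or in $\cC_p$, or in $\cU_{p'}$ with
$p' \ne p$. Then $\mu(G \setminus G') \ge s/2$.}

Call a $p$-slice $z$ \emph{good} if $S_p(G,z) \in X_\tau$. At least a
$1-2q\delta$ fraction of the slices are good. For each good $z$, choose a facet
$F_z$ of $X_\tau$ that contains $S_p(G,z)$. If we add to $G$ all cells $(x,z)$
with $z$ good and $x \in F_z$, then $S_p = H_p = F_z$ on the good slices, and the
other slices are unchanged. The result is still in $\cA_{p,\tau}$, so $G$ already
contains all of these cells. Recall that $|F_z| \ge s|V|$. There are three cases.
\begin{itemize}
\item Suppose that $G' \in \cA_{p,\tau'}$. By (a), and since $T \ge 2$, this
includes the case $G' \in \cB_p$. At least a $1-4q\delta \ge 1/2$ fraction of the
slices are good and have $S_p(G',z) \in X_{\tau'}$. On each of these slices, $G'$
is disjoint from at least $s|V|$ of the cells $(x,z)$ with $x \in F_z$.
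\item Suppose that $G' \in \cL_p$, or that $G' \in \cU_{p'}$ with $p'<p$. Then
$G'$ is $p$-light, so
$\mu(G \setminus G') \ge (1-2q\delta)(1-q\delta)s \ge s/2$.
\item Suppose that $G' \in \cU_{p'}$ with $p'>p$. Then $G'$ meets at most a
$q\delta$ fraction of the $p$-slices, so
$\mu(G \setminus G') \ge (1-3q\delta)s \ge s/2$.
\end{itemize}

\subsection{Four regions}

We take four disjoint regions, indexed by $i \in \Z_4$, and we write $G_i$ for
the part of a set $G$ in region $i$. The even regions take the periods in
increasing order, and the odd regions take them in decreasing order. That is,
$\cA^i_{p,\tau}$ means $\cA_{p,\tau}$ if $i$ is even and $\cA_{q+1-p,\tau}$ if
$i$ is odd, and likewise for $\cB^i_p$ and $\cC^i_p$. We say that $G$ has
\emph{mode $i$} at $(p,\tau)$ if
\begin{equation*}
G_i \in \cA^i_{p,\tau}, \qquad
G_{i-1} \in \cC^{i-1}_p, \qquad
G_{i+1} \in \cB^{i+1}_p, \qquad
G_{i+2} \in \cB^{i+2}_p.
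\end{equation*}
The layer $Y_{p,\tau}$ consists of all sets that have some mode at $(p,\tau)$. We
order these $qT$ layers lexicographically. Let
$N_p(G) = \{i : G_i \notin \cB^i_p\}$, and note that mode $i$ implies
$N_p(G) \subseteq \{i-1,i\}$.

\paragraph{\bf Convexity within a period.}
Suppose that $G$ has mode $i$ at $(p,\tau)$ and mode $j$ at $(p,\tau')$. If
$i=j$, then by (a) it has mode $i$ at all times in between. If $i \ne j$, then
$i \in N_p(G)$ implies $i=j-1$, and $j \in N_p(G)$ implies $j=i-1$. These cannot
both hold in $\Z_4$, so we may assume that $i \notin N_p(G)$. By (a), the set $G$
then has mode $i$ throughout period $p$.

\paragraph{\bf Convexity across periods.}
Suppose that $G$ lies in layers of periods $p<p'$. We show that it lies in every
layer of periods $p, \dots, p'$. By (c):
\begin{itemize}
\item If $i$ is even, then $G_i \in \cB^i_r$ for $p \le r<p'$, and
$G_i \in \cC^i_{p'}$.
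\item If $i$ is odd, then $G_i \in \cB^i_r$ for $p<r \le p'$, and
$G_i \in \cC^i_p$.
\end{itemize}
Let $p \le r \le p'$. If $N_r(G) = \emptyset$, which is always the case when
$p<r<p'$, then $G$ has every mode throughout period $r$. Otherwise
$r \in \{p,p'\}$, and all elements of $N_r(G)$ have the same parity. Since $G$
has a mode at some time in period $r$, it follows that $N_r(G) = \{j\}$ for a
single $j$. We have $G_j \in \cC^j_r$, so $G$ has mode $j+1$ throughout period
$r$.

\paragraph{\bf Density and slack.}
By (d), every face contains at most a $(\delta + 4\delta/8)/4 \le \delta$
fraction of the $4g^q$ points. Let $G$ be a facet of $Y_{p,\tau}$ with mode $i$.
Then $G_i$ is a facet of $\cA^i_{p,\tau}$. If $G'$ is a face of another layer,
then $G'_i$ satisfies one of the hypotheses of (e). Hence
$|G \setminus G'| \ge sg^q/2$, and the relative slack is $s/8$. \qed

\section{Proof of Lemma~\ref{lem:product}}
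\label{app:product}

Let $b = \lceil \log T \rceil$. Since $\binom{2b}{b} \ge T$, we can choose
distinct $b$-element sets $c_1, \dots, c_T \subseteq [2b]$. The new ground set is
$V \times [D] \times [2b]$. We call a pair $(x,i) \in V \times [D]$ a \emph{box}
of $x$. Its \emph{content} in a set $G$ is $\{a : (x,i,a) \in G\}$. We define:
\begin{itemize}
\item $M(G) \subseteq \Omega$ is the set of types of the boxes with non-empty
content.
\item $J_t(G) \subseteq M(G)$ is the set of types of the boxes whose content is
not a subset of $c_t$.
\item $W(G) \subseteq V$ is the set of points that have a box with at least $b$
elements.
\end{itemize}
The layer $Z_{t,\tau}$ consists of all sets $G$ that satisfy four conditions:
\begin{enumerate}
\item $M(G) \in X_t$.
\item $J_t(G) \in X_{t'}$ for some $t' \ne t$.
\item The content of every box either has fewer than $b$ elements or equals
$c_t$.
\item $W(G) \in Y_\tau$.
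\end{enumerate}
Each condition holds for $\emptyset$ and is preserved under taking subsets, so
$Z_{t,\tau}$ is a complex. We order the layers lexicographically.

\paragraph{\bf Convexity.}
For fixed $t$, only condition~4 depends on $\tau$, so convexity is inherited from
$Y$. Now suppose that $G$ lies in layers with first indices $t<t'$. Since
$c_t \ne c_{t'}$, every box has fewer than $b$ elements, and so
$W(G) = \emptyset$. Moreover, we have $M(G) \in X_t \cap X_{t'}$. Let
$t \le r \le t'$. Then $M(G) \in X_r$, and $J_r(G)$ lies in both $X_t$ and
$X_{t'}$. At least one of $t$ and $t'$ differs from $r$. Hence
$G \in Z_{r,\tau}$ for every $\tau$.

\paragraph{\bf Slack.}
Let $G$ be a facet of $Z_{t,\tau}$. Choose a facet $F \supseteq M(G)$ of $X_t$,
and a facet $F' \supseteq W(G)$ of $Y_\tau$. Let $U = F \setminus J_t(G)$. By
condition~2 we have $|U| \ge \kappa$. Consider a box of a point of $F'$ whose
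type lies in $U$. Its content is a subset of $c_t$, and enlarging the content to
$c_t$ preserves all four conditions. Since $G$ is a facet, the content is already
$c_t$. So all but at most $u$ points of $F'$ have at least $h$ boxes with content
$c_t$.

Let $G'$ be a face of a different layer $Z_{t',\tau'}$. If $t' \ne t$, then by
condition~3 no box of $G'$ contains all of $c_t$, and we have $|F'| \ge \lambda$.
If $t'=t$, then $|F' \setminus W(G')| \ge \lambda$. In both cases there are at
least $\lambda$ points of $F'$ that have no box containing $c_t$ in $G'$. Hence
$|G \setminus G'| \ge h(\lambda-u)$. \qed

\section{Proof of Lemma~\ref{lem:long}}
\label{app:long}

\paragraph{\bf Step 1.}
Let $q = 2^k$ and $\delta = 1/(8q^2)$. We start with the layering on $8q^2$
points whose $t$-th layer is $\{\emptyset,\{t\}\}$. It has density $\delta$ and
relative slack $\delta$. We apply Lemma~\ref{lem:repeat} $k$ times, and keep the
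first $2^{k^2}$ layers. The result is a layering $X$ with relative slack
$s = \delta 8^{-k} = 2^{-5k-3}$. Each application multiplies the logarithm of the
number of points by at most $2q$. So $X$ has $g$ points, where
\begin{equation*}
\log g \le (2k+3)(2q)^k \le 2^{2k^2}.
\end{equation*}

\paragraph{\bf Step 2.}
We apply Lemma~\ref{lem:product} $k-1$ times. The first factor is always $X$, and
the second factor is the previous result, which is initially $X$. We give each
point one box of every type, so that $D=g$, $h=sg$, and $u=0$. The result is a
layering $X'$ with length $2^{k^3}$ and slack $(sg)^k$, on $g' \le (2k^2g)^k$
points. Since $k \ge 3$, we have $(s/2k^2)^k \ge 2^{-8k^2}$. So $X'$ has relative
slack $s' = 2^{-8k^2}$, and $\log g' \le 2^{3k^2} = r$.

\paragraph{\bf Step 3.}
Let $n = 2^{14k^2r}$ and $D = 15k^2 \cdot 2^{11k^2}$, so that $s'D = 15k^2r$. Let
$V$ be any set with $|V| \le n$. Choose each value $\type(x,i)$ independently and
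uniformly from the ground set of $X'$. For a fixed set $U$ with $|U| \ge s'g'$,
the probability that a given point has no box with type in $U$ is at most
$e^{-s'D}$. So the probability that there is such a set $U$ that is missed by
$g'$ different points is at most
\begin{equation*}
2^{g'} \cdot n^{g'} \cdot e^{-s'Dg'} = \bigl(2n \cdot e^{-15k^2r}\bigr)^{g'} < 1.
\end{equation*}
Hence we can apply Lemma~\ref{lem:product} with first factor $X'$, with $h=1$ and
$u=g'$, and with any second factor that has at most $n$ points and slack greater
than $g'$. This multiplies the length by $2^{k^3}$, reduces the slack by $g'$,
and multiplies the number of points by $2k^3D \le 2^{13k^2}$.

We start with two layers, consisting of all subsets of two disjoint sets of size
$rg'+1$. This layering has slack $rg'+1$, and at most $2^{3r}$ points. We apply
the product $r$ times. The number of points never exceeds
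$2^{3r+13k^2r} \le n$, and the slack remains positive. The final length is
greater than $2^{k^3r}$, and we discard the surplus layers. \qed

\section{Proof of Lemma~\ref{lem:register}}
\label{app:register}

\paragraph{\bf Part 1.}
The inclusion in $I_t$ is immediate. Every face of $\Lambda_t$ lies in a set
$h \cup \{z_{w,t} : w \notin \supp h\}$ with $\supp h \in P_t$. Choose
$y \notin \supp h$ with $\supp h \cup \{y\} \in X_t$. Choose $a$ so that the
labels of $h' = h \cup \{(y,a,v)\}$ sum to $y$. Then $(h',y)$ is valid, and
$F(h',y)$ contains the given face.

\paragraph{\bf Part 2.}
Let $\sigma \subseteq F(h,y)$ be a face in $A_{t,v} \setminus \Lambda_t$. There
are two cases.
\begin{itemize}
\item Suppose that $\sigma$ contains both $h(y)$ and $z_{y,t}$. No idle or
transition complex has a face with two vertices at one position. In an active
complex, such a pair determines both the stage and the symbol.
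\item Otherwise, the only possible reason for $\sigma \notin \Lambda_t$ is that
$h \subseteq \sigma$ and $\supp h$ is a facet of $X_t$. By separation, $\supp h$
lies in no other layer, and in none of the complexes $P_r$. So $\sigma$ lies in
no idle or transition complex. Any facet of an active complex that contains
$\sigma$ has stage $t$ and word $h$. The checksum condition then determines $y$,
and hence $v$.
\end{itemize}

\paragraph{\bf Part 3.}
The face has no blank of stage $t+1$, so all of its blanks have stage $t$. Its
support lies in $P_t \cup P_{t+1}$, and also in $X_u$ for some $u \le t$. If the
support lies in $P_{t+1}$, then by convexity it lies in $X_t \cap X_{t+1}$, and
so by~\eqref{eq:P} it lies in $P_t$.

\paragraph{\bf Part 4.}
For each face $\rho \in I_t$ that has no blank of stage $t$, let $\bar\rho$ be
obtained by adding $z_{w,t}$ at every position $w$ that $\rho$ does not use. Then
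$|\bar\rho| = g$. The intervals $[\rho,\bar\rho]$, listed by increasing $|\rho|$,
form an ordered partition of $I_t$. Such an interval is contained in $\Lambda_t$
if $\rho \in \Lambda_t$, and is disjoint from $\Lambda_t$ otherwise. So $I_t$ and
$I_t \setminus \Lambda_t$ are $g$-shellable. Likewise, for every $t \le K$, the
intervals $[\rho,\bar\rho]$ where $\rho$ is a word with support in $P_t$ show
that $\Lambda_t$ is $g$-shellable.

\paragraph{\bf Part 5.}
We first consider $A_{t,v} \setminus \Lambda_t$. To a valid pair $(h,y)$ we
assign the interval $[h, F(h,y)]$ if $\supp h$ is a facet of $X_t$, and the
interval $[h \cup \{z_{y,t}\}, F(h,y)]$ otherwise. These intervals lie in
$A_{t,v} \setminus \Lambda_t$. By the two cases in part~2, each face
$\sigma \in A_{t,v} \setminus \Lambda_t$ lies in exactly one of them. The word
$h$ is the set of letters in $\sigma$, and $y$ is given by the checksum or by the
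position that holds two vertices. Two nested faces with the same word have the
same $y$. So listing the intervals by increasing $|h|$ gives an ordered
partition.

We now consider $A_{t,v}$. We list its facets by increasing $|h|$, breaking ties
arbitrarily, and we verify~\eqref{eq:shelling}. Let $F' = F(h',y')$ precede
$F = F(h,y)$, and let $h_0 = h \setminus \{h(y)\}$. A proper subset of a face of
$X_t$ is not a facet, so the checksum condition is vacuous for proper subwords
of~$h$. There are three cases.
\begin{itemize}
\item Suppose that some letter $x \in h_0$ is not in $h'$. Then
$x \in F \setminus F'$, and $F \setminus \{x\}$ lies in the earlier facet
$F(h \setminus \{x\}, y)$.
\item Suppose that $h'=h$. Then $y' \ne y$, so $x = z_{y,t}$ lies in
$F \setminus F'$, and $F \setminus \{x\} \subseteq F'$.
\item Suppose that $h_0 \subseteq h'$ and $h' \ne h$. Since $|h'| \le |h|$, the
letter $x = h(y)$ is not in $F'$. We have
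\begin{equation*}
F \setminus \{x\} = h_0 \cup \{z_{w,t} : w \notin \supp h_0\}.
\end{equation*}
If $y' \in \supp h_0$, then $(h_0,y')$ is valid, and this set lies in the earlier
facet $F(h_0,y')$. Otherwise $h' = h_0 \cup \{h'(y')\}$, and this set lies in
$F'$.
\end{itemize}
So the order is a shelling, and every facet has $g+1$ vertices. \qed

\end{document}
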